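\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cG}{\mathcal G}
\newcommand{\ka}{\kappa}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Maxwell-Dirac system with white noise]{The Maxwell-Dirac system with space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional Maxwell-Dirac system with a divergence-free space-time white noise added to the current. We find the limit of its solutions as an ultraviolet cutoff is removed, for smooth data of any size and for all times. The spinor tends weakly to zero, its charge turns at once into a gas streaming at the speed of light, and the potential converges to the field of this gas plus a Gaussian field. No mass counterterm gives a non-zero limiting spinor. If the noise is weakened at the critical rate, the limit is instead the gauge covariant hard thermal loop system of plasma physics. The only a priori bound used is conservation of charge.
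\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Maxwell-Dirac equations on $\T^3=(\R/2\pi\Z)^3$, in Lorenz gauge and with a random current,
\begin{equation}\label{MD}
\left\{
\begin{aligned}
 i\partial_t\psi&=(D+M\beta+V[A])\psi,\\
 \Box A&=J[\psi]-J_b+(0,\sqrt{2\nu}\,\xi),
\end{aligned}
\right.
\end{equation}
with smooth deterministic initial data
\[
 \psi(0)=\psi_0,\qquad A(0)=a_0,\qquad \partial_tA(0)=a_1 .
\]
The spinor $\psi$ takes values in $\C^4$ and the potential $A=(A^0,\mathbf A)$ in $\R\times\R^3$. The mass $M$ is real and $\nu\ge0$. The matrices $\alpha_1,\alpha_2,\alpha_3,\beta$ are Hermitian, anticommute and square to the identity. We write $\Box=\partial_t^2-\Delta$ and
\[
 D=-i\alpha\cdot\nabla,\qquad V[A]=A^0-\alpha\cdot\mathbf A,\qquad J[\psi]=(|\psi|^2,\psi^*\alpha\psi).
\]
The torus is given total measure one, and $J_b=(\norm{\psi_0}_{L^2}^2,0)$ is a neutralising background. The noise is the mean-zero, divergence-free part of space-time white noise,
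\[
 \xi=\sum_{k\in\Z^3\setminus\{0\}}e^{ik\cdot x}\Bigl(I-\frac{k\otimes k}{|k|^2}\Bigr)\frac{dB_k}{dt}.
\]
Here the $B_k$ are standard complex Brownian motions in $\C^3$, independent apart from the relation $B_{-k}=\overline{B_k}$. Such a noise is compatible with Gauss' law and the Lorenz condition. Both persist if the data satisfy them, although we shall not need this.

Let $Z$ solve $\Box Z=\sqrt{2\nu}\,\xi$. Problem \eqref{MD} corresponds to zero data for $Z$. To include thermal radiation, we more generally draw these data, independently of $\xi$, from the Gibbs measure of the free Maxwell field at a temperature $\theta\ge0$. The field $Z$ has spatial regularity just below $-1/2$, so the product $V[A]\psi$ has no classical meaning.

We therefore regularise the interaction. Fix a smooth radial function $0\le\varrho\le1$, supported in the unit ball and equal to one near the origin, and let $P_N$ be the Fourier multiplier with symbol $\varrho(k/N)$. Writing the potential as $a_N+(0,\eps Z)$, we consider
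\begin{equation}\label{MDN}
\left\{
\begin{aligned}
 i\partial_t\psi_N&=(D+M\beta+V[P_Na_N]+\Phi)\psi_N,\qquad \Phi=-\eps\,\alpha\cdot P_NZ,\\
 \Box a_N&=P_NJ[\psi_N]-J_b,
\end{aligned}
\right.
\end{equation}
with data $(\psi_0,P_Na_0,P_Na_1)$. The original problem has $\eps=1$. This cutoff respects gauge invariance and conserves the charge $\norm{\psi_N(t)}_{L^2}^2$. The field $a_N$ has finitely many Fourier modes, each forced by a term bounded by the charge. Picard iteration thus gives a unique global solution, which is adapted and smooth in $x$.

The problem is to determine what happens as $N\to\infty$. We show that for \eqref{MD} the potential and the current converge for all times, and we compute their limits. The limit does not solve a Dirac equation: all of the charge is carried by a gas of massless particles. We also find the limit at the noise level $\eps\sim N^{-1/2}$, where the spinor and the gas coexist.

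The deterministic system was solved locally in time by Gross \cite{Gross}, and globally for small localised data on $\R^3$ by Georgiev \cite{Georgiev}. Almost optimal local well-posedness is due to D'Ancona, Foschi and Selberg \cite{DFS}. The energy has no sign and the charge is scale invariant, and global regularity for general large data is not known.

For scalar wave equations with white noise forcing or Gibbs data, a divergent mass counterterm often produces a non-trivial limit, see \cite{GKO,BDNY}. Without the counterterm the solutions may tend to zero, while a suitably weakened noise leads to a modified deterministic equation. This was shown in \cite{HRW} for a parabolic model and in \cite{OOR} for a wave equation. The work closest to ours is that of Bringmann and Rodnianski \cite{BR}. They constructed a renormalised charged scalar field on $\T^2$ in a gauge potential driven by white noise, and identified an obstruction to letting the matter act back on the potential. We know of no earlier result on the limit of \eqref{MDN}.

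In physics, the effect of short thermal waves on long ones is described by hard thermal loops. For a Dirac field they were computed by Klimov \cite{Klimov} and Weldon \cite{Weldon}, given a gauge invariant Lagrangian by Braaten and Pisarski \cite{BP}, and recast as kinetic equations by Blaizot and Iancu \cite{BI}. These derivations are formal. B\"odeker, McLerran and Smilga \cite{BMS} observed that in classical gauge theory such terms diverge with the cutoff and are non-local. This is why a local counterterm cannot be expected to remove them.

Our proofs construct approximate solutions by geometric optics and compare them with $\psi_N$ in the charge norm, in the manner of the relative energy method \cite{Dafermos}. When $\eps=1$, the ansatz for a fast wave is built on Volkov's solution of the Dirac equation in a plane wave \cite{Volkov}.

Section \ref{Prelim} collects notation and basic estimates, and Section \ref{Main} contains the theorems and an outline of the argument. The comparison principle is proved in Section \ref{Stability}, and fast waves are constructed in Section \ref{Fast}. The three theorems are proved in Sections \ref{White}, \ref{Mass} and \ref{Weak}. An oscillatory integral estimate used in all of them is proved last, in Section \ref{Nonres}.

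\section{Preliminaries}\label{Prelim}

Throughout, $T>0$ is fixed and $N$ is large. Implicit constants may depend on $T,\theta,\nu,\varrho$ and the data, and on $M$ except in Section \ref{Mass}. They never depend on $N$ or on a summation index. The measure $d\om$ on $S^2$ has total mass one, and $\langle n\rangle=(1+|n|^2)^{1/2}$.

\subsection{Dirac matrices}

For $\om\in S^2$ let $\Pi_\om=\frac12(I+\alpha\cdot\om)$. This is an orthogonal projection, and $\Pi_\om+\Pi_{-\om}=I$. The anticommutation relations give
\begin{equation}\label{alg1}
 \Pi_\om\alpha\Pi_\om=\om\Pi_\om,\qquad \beta\Pi_\om=\Pi_{-\om}\beta,\qquad
 (\alpha\cdot e)\Pi_\om=\Pi_{-\om}(\alpha\cdot e)\quad\text{if }e\perp\om .
\end{equation}
By the first of these,
\begin{equation}\label{alg2}
 \Pi_\om\Pi_{-\om'}\Pi_\om=\tfrac12(1-\om\cdot\om')\Pi_\om,\qquad
 \norm{\Pi_{-\om'}\Pi_\om}=\tfrac12|\om-\om'|.
\end{equation}
Put $L=i\partial_t-D$. For a phase $\phi=\tau(\om\cdot x-t)$ we have
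\begin{equation}\label{alg3}
 L(e^{i\phi}u)=e^{i\phi}(2\tau\Pi_{-\om}u+Lu).
\end{equation}
Given a potential $a$, let $\nabla_\om=\partial_t+\om\cdot\nabla+i(a^0-\om\cdot\mathbf a)$. If $u=\Pi_\om u$, then \eqref{alg1} implies
\begin{equation}\label{alg4}
 \Pi_\om(L-M\beta-V[a])u=i\nabla_\om u,\qquad J[u]=(1,\om)|u|^2 .
\end{equation}

\subsection{The radiation field}

Let $e_1(k),e_2(k)$ be a real orthonormal basis of $k^\perp$. By Duhamel's formula,
\[
 Z=\sum_{k\ne0}\sum_{\ell=1,2}\frac{e_\ell(k)}{\sqrt2|k|}
 \bigl(z_{k,\ell}(t)e^{i(k\cdot x-|k|t)}+\text{c.c.}\bigr),
\]
where
\[
 z_{k,\ell}(t)=z_{k,\ell}(0)+i\sqrt\nu\int_0^te^{i|k|s}e_\ell(k)\cdot dB_k(s).
\]
Under the Gibbs measure, the $z_{k,\ell}(0)$ are independent circular complex Gaussians of variance $\theta$. Together with the Brownian motions they generate our filtration $(\mathcal F_t)$.

We use indices $\ka=(k,\ell,\pm)$ with $0<|k|\le N$, and write $\bar\ka=(k,\ell,\mp)$. Let $z_\ka$ be $z_{k,\ell}$ for the upper sign and its conjugate for the lower sign. Set
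\begin{gather*}
 \om_\ka=k/|k|,\qquad \tau_\ka=\pm|k|,\qquad n_\ka=\pm k,\qquad
 \phi_\ka=\tau_\ka(\om_\ka\cdot x-t),\\
 e_\ka=e_\ell(k),\qquad \Gamma_\ka=-\alpha\cdot e_\ka,\\
 c_\ka=\frac{\varrho(k/N)}{\sqrt2|k|},\qquad
 \sigma=\sum_\ka c_\ka^2\sim N,\qquad \gamma_\ka=\frac{c_\ka}{\sqrt\sigma}.
\end{gather*}
Then $\Gamma_\ka^2=I$, $\Gamma_\ka\Pi_{-\om_\ka}=\Pi_{\om_\ka}\Gamma_\ka$, and
\[
 \Phi=\eps\sqrt\sigma\sum_\ka\gamma_\ka z_\ka e^{i\phi_\ka}\Gamma_\ka .
\]
We write $\ka\sim\ka'$ if $k'=\pm k$, and call the equivalence classes \emph{blocks}. A block has eight elements, and the processes in different blocks are independent. With $\Theta(t)=\theta+\nu t$, the It\^o isometry gives
\begin{equation}\label{cov}
 \E z_{\bar\ka}(t)z_\ka(s)=\Theta(t\wedge s),\qquad
 |\E z_{\ka'}(t)z_\ka(s)|\le\nu/|k|\quad\text{if }\ka'\ne\bar\ka .
\end{equation}
In the second case the covariance either vanishes or is a multiple of $\int_0^{t\wedge s}e^{\pm2i|k|r}\,dr$.

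\subsection{Lattice sums}

Given a direction $\om\in S^2$, put
\[
 \vartheta_\ka=|\om_\ka-\om|,\qquad h_\ka=\min(1/\vartheta_\ka,|k|)\ge1/2 .
\]

\begin{lemma}\label{Sums}
We have
\begin{equation}\label{sum0}
 \sum\gamma_\ka^2=1,\qquad \sum\gamma_\ka^2\Pi_{-\om_\ka}=\tfrac12I,\qquad \sum\gamma_\ka^4\lesssim N^{-2}.
\end{equation}
Moreover, uniformly in $\om\in S^2$, $n\in\R^3$ and $1\le R\le2N$,
\begin{gather}
 \sum_{|n_\ka-n|\le R}\gamma_\ka^2\lesssim\frac RN,\qquad
 \sum_{|n_\ka-n|\le R}\gamma_\ka^2h_\ka^2\lesssim\frac{R\log N}N,\label{sum1}\\
 \sum\frac{\gamma_\ka^2}{\langle n_\ka-n\rangle}\lesssim\frac{\log N}N,\qquad
 \sum_{|k|>R}\frac{h_\ka^2}{|k|^4}\lesssim\frac{\log N}R,\label{sum2}\\
 \Bigl|\sum\gamma_\ka^2g(\om_\ka)-\int_{S^2}g\,d\om\Bigr|\lesssim\frac{\log N}N\norm g_{C^1}.\label{sum3}
\end{gather}
\end{lemma}

\begin{proof}
The second identity in \eqref{sum0} follows from the symmetry $k\mapsto-k$, and the bound from $\gamma_\ka^2\lesssim N^{-1}|k|^{-2}$. The sum of $|k|^{-2}$ over any ball of radius $R$ is $O(R)$. Since $|k|\vartheta_\ka\ge\operatorname{dist}(k,\R\om)$, we have
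\[
 |k|^{-2}h_\ka^2\lesssim\langle\operatorname{dist}(k,\R\om)\rangle^{-2},
\]
and the sum of this over such a ball is $O(R\log N)$. This proves \eqref{sum1}, and \eqref{sum2} follows by dyadic summation.

For \eqref{sum3}, compare the sum of $\varrho(k/N)^2|k|^{-2}g(k/|k|)$ with its integral. The gradient is $O(|k|^{-3}\norm g_{C^1})$, so the error is $O(\log N\norm g_{C^1})$. As $\varrho$ is radial, the integral is a multiple of $\int g\,d\om$, and the choice $g=1$ identifies the factor.
\end{proof}

\subsection{Random variables}

For a random field $X$ on $I\times\T^3$, where $I\subset[0,T]$, the notation $X=\cO(B)$ means that
\[
 \sup_{t,x}\norm{X(t,x)}_{L^q(\Omega)}\le C_qB\qquad\text{for every }q<\infty .
\]
Such bounds can be multiplied, and they imply $\E\norm X_{L^1(I;L^q)}\le C_q|I|B$. On Gaussian polynomials of degree at most two, and on their closure, all $L^q(\Omega)$ norms with $q<\infty$ are equivalent \cite[Chapter 5]{Janson}. For such fields it is enough to check $q=2$.

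A random variable has \emph{type} $\ka$ if its components lie in the closed linear span of the $z_{\ka''}(s)$ with $\ka''\sim\ka$. For $\ka\not\sim\ka'$, it has \emph{type} $(\ka,\ka')$ if they lie in the closed span of products of a variable of type $\ka$ and one of type $\ka'$. Independence of the blocks gives
\begin{equation}\label{orth}
 \E\Bigl|\sum_iX_i\Bigr|^2\lesssim\sum_i\E|X_i|^2
\end{equation}
in each of three situations:
\begin{itemize}
\item $i=\ka$, and $X_i$ has type $\ka$;
\item $i=(\ka,\ka')$ with $\ka\not\sim\ka'$, and $X_i$ has that type;
\item $i=(\ka,\ka')$ with $\ka\sim\ka'$, and $X_i$ is a centred function of that block.
\end{itemize}
Indeed, each term is orthogonal to all but a bounded number of the others. In a double sum, the terms with $\ka\not\sim\ka'$ form the \emph{off-diagonal part} and the others the \emph{diagonal part}.

\begin{lemma}\label{Current}
Fix $t$ and a $\sigma$-algebra $\cG$. Let $v_\ka$ be random spinors on $\T^3$ with $\E\norm{v_\ka}_{W^{1,4}}^4\le B^4$. Suppose that, conditionally on $\cG$, they are centred and different blocks are independent. Then $w=\sum\gamma_\ka e^{i\phi_\ka}v_\ka$ satisfies
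\[
 \E\norm w_{H^{-1/2}}^2\lesssim B^2\frac{\log N}N,\qquad
 \E\norm{J[w]-\E(J[w]\mid\cG)}_{H^{-1/2}}^2\lesssim B^4\frac{\log N}N .
\]
\end{lemma}

\begin{proof}
We have $\norm{e^{in\cdot x}g}_{H^{-1/2}}\lesssim\langle n\rangle^{-1/2}\norm g_{H^1}$. The orthogonality behind \eqref{orth} holds conditionally, with values in $H^{-1/2}$. The two expectations are therefore bounded by multiples of $B^2\sum\gamma_\ka^2\langle n_\ka\rangle^{-1}$ and $B^4\sum\gamma_\ka^2\gamma_{\ka'}^2\langle n_\ka-n_{\ka'}\rangle^{-1}$. Now use \eqref{sum2}.
\end{proof}

\subsection{A damped resolvent}

On an interval $I=[t_1,t_2]\subset[0,T]$ define
\[
 \cR Y(t)=-i\int_{t_1}^te^{-(t-s)(\Lambda+iD)}Y(s)\,ds,\qquad \Lambda=N^{1/2}.
\]
Then $\cR Y(t_1)=0$ and
\begin{equation}\label{LR}
 L\cR Y=Y-i\Lambda\cR Y .
\end{equation}
A random field $y$ is an \emph{amplitude of size} $B$ if it has degree at most two in the Gaussian variables and, for all $x$, all $s,t\in I$ and all $|\mu|\le4$,
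\[
 \norm{\partial_x^\mu y(t,x)}_{L^2(\Omega)}\lesssim B,\qquad
 \norm{\partial_x^\mu y(t,x)-\partial_x^\mu y(s,x)}_{L^2(\Omega)}\lesssim BN^{1/6}|t-s|^{1/2}.
\]
The following result, proved in Section \ref{Nonres}, lists the errors that $\cR$ removes.

\begin{proposition}\label{NR}
Let $\phi=\tau(\om\cdot x-t)$, where $\tau\om\in\Z^3$ and $0\le|\tau|\le N$. Then
\[
 \Lambda\cR Y=\cO(BN^{-1/20})
\]
in each of the following cases.
\begin{enumerate}
\item[(i)] $Y=e^{i\phi}y$, where $|\tau|\ge N^{7/12}$, $y$ is an amplitude of size $B$, and $\Pi_\om y=0$.
\item[(ii)] $Y=\sum\gamma_\ka e^{i\phi_\ka}y_\ka$, where $y_\ka$ is an amplitude of type $\ka$ and size $B$, and $\Pi_{\om_\ka}y_\ka=0$.
\item[(iii)] $Y=\sum_{\ka\not\sim\ka'}\gamma_\ka\gamma_{\ka'}e^{i(\phi+\phi_\ka+\phi_{\ka'})}y_{\ka\ka'}$, where $y_{\ka\ka'}$ is an amplitude of type $(\ka,\ka')$ and size $B(h_\ka+h_{\ka'})$.
\end{enumerate}
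\end{proposition}

Case (iii) includes $\phi=0$ with amplitudes of size $B$, since $h_\ka\ge1/2$.

\section{Main results}\label{Main}

To a smooth current $j$ we associate the potential $a$ defined by
\begin{equation}\label{aeq}
 \Box a=j-J_b,\qquad (a,\partial_ta)(0)=(a_0,a_1).
\end{equation}
All limits below hold in probability as $N\to\infty$. There is no restriction on the size of the data.

\begin{theorem}[White noise]\label{T1}
Let $\eps=1$, $\theta=0$ and $\nu>0$. Write $J[\psi_0]=(\rho_0,\mathbf j_0)$, set
\begin{equation}\label{dust}
 j(t,x)=\int_{S^2}(1,\om)\,(\rho_0-\om\cdot\mathbf j_0)(x-t\om)\,d\om,
\end{equation}
and define $a$ by \eqref{aeq}. Then $a_N\to a$ in $C([0,T];L^2)$ for every $T>0$. Moreover, for every $t>0$,
\[
 \psi_N(t)\to0\ \text{ in }H^{-1/2},\qquad J[\psi_N(t)]\to j(t)\ \text{ in }H^{-2}.
\]
\end{theorem}

Since $\rho_0\ge|\mathbf j_0|$, formula \eqref{dust} is the current of a gas of particles moving freely at the speed of light. It is gauge invariant and does not depend on $M$, $\nu$ or $\varrho$. The charge density is continuous at $t=0$, whereas the spatial current jumps from $\mathbf j_0$ to $-\mathbf j_0/3$.

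\begin{theorem}[No mass renormalisation]\label{T2}
Let $\eps=1$ and $\theta+\nu>0$, and replace $M$ in \eqref{MDN} by an arbitrary real sequence $M_N$. Then
\[
 \int_0^T\!\!\int\psi_N^*\chi\,dx\,dt\to0\qquad\text{for every }\chi\in C_c^\infty((0,T)\times\T^3;\C^4).
\]
\end{theorem}

For weak noise the limit consists of a spinor $\chi(t,x)$, a potential $a$, a spinor $W(t,x,\om)$ and a density $f(t,x,\om)$. They solve \eqref{aeq} together with
\begin{equation}\label{HTL}
\left\{
\begin{gathered}
 i\partial_t\chi=(D+M\beta+V[a])\chi+\int_{S^2}W\,d\om,\qquad
 i\nabla_\om W=\Theta(t)\Pi_{-\om}\chi,\\
 (\partial_t+\om\cdot\nabla)f=2\operatorname{Im}(W^*\chi),\qquad
 j=J[\chi]+\int_{S^2}(1,\om)f\,d\om,
\end{gathered}
\right.
\end{equation}
where $\chi(0)=\psi_0$, $W(0)=0$ and $f(0)=0$. This system is semilinear. Iteration in the Sobolev algebras on $\T^3$ and $\T^3\times S^2$, with the usual product estimates, gives a unique smooth solution on a maximal interval $[0,T_*)$.

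\begin{theorem}[Weak noise]\label{T3}
Let $\eps=\sigma^{-1/2}$, $\theta,\nu\ge0$ and $T<T_*$. Then $a_N\to a$ in $C([0,T];L^2)$, and for every $t\in[0,T]$,
\[
 \psi_N(t)\to\chi(t)\ \text{ in }H^{-1/2},\qquad J[\psi_N(t)]\to j(t)\ \text{ in }H^{-2}.
\]
\end{theorem}

\begin{remark}
Take $\nu=0$ and $a=0$ in the first line of \eqref{HTL}. A plane wave $e^{i(n\cdot x-Et)}$ with $|E|>|n|$ then satisfies
\[
 (E-\alpha\cdot n-M\beta)\chi=\frac\theta2\int_{S^2}\frac{I-\alpha\cdot\om}{E-\om\cdot n}\,d\om\;\chi .
\]
The right hand side is the self-energy of \cite{Klimov,Weldon}. Only photons contribute to its coefficient, because our spinor is a classical field.
\end{remark}

\begin{remark}
Two cases are left open. For $\eps=1$ and $\theta>0$ we prove Theorem \ref{T2} but do not identify the limiting current. In Theorem \ref{T3} we do not know whether $T_*=\infty$.
\end{remark}

Theorems \ref{T1} and \ref{T3} are reduced to a linear problem. Let $j$ be smooth on $[0,T]\times\T^3$, deterministic and independent of $N$. Define $a$ by \eqref{aeq} and put
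\[
 H=D+M\beta+V[a]+\Phi .
\]

\begin{definition}\label{Approx}
An \emph{approximate solution with current} $j$ is a sequence of adapted $H^1$-valued processes $\Psi=\Psi_N$ with the following properties. First, $\Psi(0)=\psi_0$. Second, apart from a possible jump at one deterministic time $t_0$,
\begin{equation}\label{appeq}
 i\,d\Psi=H\Psi\,dt+F\,dt+d\cM,
\end{equation}
where $\cM$ is an $L^2$-valued It\^o integral against the $z_\ka$. Third, $\Psi=\cO(1)$ and, for some $c>0$,
\begin{multline}\label{apperr}
 \E\norm F_{L^1L^2}+\bigl(\E\norm{\cM(T)}_{L^2}^2\bigr)^{1/2}
 +\E\norm{\Psi(t_0)-\Psi(t_0-)}_{L^2}\\
 +\E\norm{J[\Psi]-j}_{L^1H^{-1/2}}\lesssim N^{-c}.
\end{multline}
\end{definition}

\begin{proposition}[Stability]\label{Stab}
If $\Psi$ is an approximate solution with current $j$, then
\[
 \sup_{0\le t\le T}\bigl(\norm{\psi_N(t)-\Psi(t)}_{L^2}+\norm{a_N(t)-a(t)}_{L^2}\bigr)\to0 .
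\]
Consequently $J[\psi_N]-J[\Psi]\to0$ in $L^1(\T^3)\subset H^{-2}$, uniformly in $t$.
\end{proposition}

For Theorem \ref{T1} we build $\Psi$ in two stages. During a time of order $N^{-1/3}$, each mode $z_\ka$ excites a fast spinor wave travelling in the direction $\om_\ka$, and the amplitude of $\psi_0$ decays like an Airy function. The coefficient of each fast wave depends on the history of $z_\ka$. The key point is that it becomes almost independent of the present value of $z_\ka$, and hence of the whole future of the field. From then on the fast waves cannot recombine, and we may follow them one at a time.

For this second stage we use the parameter $K=N^\delta$. In expressions $K^C$ the letter $C$ is an absolute constant. We fix $\delta>0$ so small that $K^CN^{-1/20}\le K^{-1}$ for the finitely many values of $C$ that occur.

\begin{proposition}[Fast waves]\label{Wave}
Let $\eps=1$, $\theta=0$ and $t_0\in[0,T]$. Let $\phi=\tau(\om\cdot x-t)$ with $\tau\om\in\Z^3$ and $N/K\le|\tau|\le N$. Let $u=u_0(x-t\om)$, where $u_0=\Pi_\om u_0$ is smooth and deterministic with $\norm{u_0}_{C^6}\lesssim1$. Then on $[t_0,T]$ there are a real field $S$ and a solution $\Psi$ of \eqref{appeq} such that
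\begin{gather*}
 \Psi=e^{i\phi+iS}u+\cO(K^{-1/3}),\qquad S(t_0)=0,\qquad \nabla S=\cO(K^C),\\
 F=\cO(K^{-1/3}),\qquad \cM(t_0)=0,\qquad \E\norm{\cM(T)}_{L^2}^2\lesssim K^{-2/3}.
\end{gather*}
At time $t$, all these fields depend only on the $z_\ka(s)$ with $t_0\le s\le t$.
\end{proposition}

\section{Stability by conservation of charge}\label{Stability}

Let $\Box^{-1}G$ be the solution of $\Box v=G$ with zero data. The energy inequality and the embedding $H^{1/2}\subset L^3$ give
\begin{equation}\label{energy}
 \norm{\Box^{-1}G(t)}_{L^3}\lesssim\int_0^t\norm{G(s)}_{H^{-1/2}}\,ds .
\end{equation}
A source that is only integrable costs an arbitrarily small power of $N$.

\begin{lemma}\label{L1}
For each $b>0$ there is $p\in(2,3]$ such that, for $t\le T$,
\[
 \norm{P_N\Box^{-1}G(t)}_{L^p}\lesssim N^b\sup_{s\le t}\norm{G(s)}_{L^1}.
\]
\end{lemma}

\begin{proof}
Free waves on $\R^3$ satisfy the Strichartz estimate \cite{KT}
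\[
 \norm v_{L^r_tL^{\tilde r}_x}\lesssim\norm{(v,\partial_tv)(0)}_{\dot H^{2/r}\times\dot H^{2/r-1}},
 \qquad \frac1r+\frac1{\tilde r}=\frac12,\quad r>2 .
\]
Take $r$ close to $2$, and use Sobolev embedding and finite speed of propagation. On $\T^3$ this gives, for every $s>0$,
\[
 \norm{|\nabla|^{-1}\sin(t|\nabla|)g}_{L^1([0,T];L^\infty)}\lesssim\norm g_{H^s}.
\]
By duality, $\Box^{-1}$ maps $L^\infty L^1$ to $L^\infty H^{-s}$. Finally, $P_N$ maps $H^{-s}$ to $L^p$ with norm $O(N^{s+3/2-3/p})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Stab}]
Take $p$ from Lemma \ref{L1} with $b=c/4$, and define $q$ by $1/p+1/q=1/2$. Put
\[
 r=\psi_N-\Psi,\qquad R(t)=\sup_{s\le t}\norm{r(s)}_{L^2},\qquad g(t)=\norm{\Psi(t)}_{L^q}.
\]
Let $U(t)$ be the propagator of $H_N=H+V[P_Na_N-a]$. The potential $H_N-D$ is Hermitian, adapted, continuous in $t$ and smooth in $x$. Hence $U$ is unitary and adapted, and it preserves $H^1$. We have $U^{-1}\psi_N=\psi_0$ and, away from the jump,
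\[
 i\,d(U^{-1}\Psi)=U^{-1}\bigl(F\,dt-V[P_Na_N-a]\Psi\,dt+d\cM\bigr).
\]
By unitarity and the It\^o isometry, $\int U^{-1}d\cM$ has the same second moment as $\cM$. Doob's inequality and \eqref{apperr} therefore give
\begin{equation}\label{st1}
 R(t)\le X_1+C\int_0^tg\,\norm{P_Na_N-a}_{L^p}\,ds,\qquad \E X_1\lesssim N^{-c}.
\end{equation}

For the potential we have $a_N-P_Na=P_N\Box^{-1}(J[\psi_N]-j)$, where
\[
 J[\psi_N]-j=(J[\Psi]-j)+O(|r||\Psi|)+J[r].
\]
Apply \eqref{energy} to the first two terms, using $L^{p'}\subset L^{3/2}\subset H^{-1/2}$ for the second. Apply Lemma \ref{L1} to the third. Since $a$ is smooth and $P_N$ is uniformly bounded on $L^p$, we obtain
\begin{equation}\label{st2}
 \norm{(a_N-a)(t)}_{L^p}+\norm{(P_Na_N-a)(t)}_{L^p}
 \lesssim X_2+\norm g_{L^1}R(t)+N^{c/4}R(t)^2,
\end{equation}
where $\E X_2\lesssim N^{-c}$.

Consider the event on which $\norm g_{L^1}\le G_0$ and $X_1+X_2\le N^{-c/2}$. Its complement has probability $O(G_0^{-1}+N^{-c/2})$. Let $\widetilde R(t)$ be the right hand side of \eqref{st1}, which is continuous in $t$. As long as $\widetilde R\le N^{-c/4}$, the last term in \eqref{st2} is at most $\widetilde R$, and Gronwall's inequality yields $\widetilde R\le C(G_0)N^{-c/2}$. For large $N$, continuity extends this bound to $[0,T]$, and then \eqref{st2} controls $a_N-a$. Let first $N$ and then $G_0$ tend to infinity.
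\end{proof}

\section{Fast waves}\label{Fast}

Here we prove Proposition \ref{Wave}. The quantities $\vartheta_\ka$ and $h_\ka$ refer to the given direction $\om$. Call $\ka$ \emph{low} if $|k|\le K$, \emph{collinear} if $|k|>K$ and $|k|\vartheta_\ka\le1$, and \emph{regular} otherwise. Each class is invariant under $\ka\mapsto\bar\ka$. Split $\Phi=\Phi_{\rm lo}+\Phi_{\rm co}+\Phi_{\rm re}$ accordingly. By \eqref{sum2},
\begin{equation}\label{tail}
 \sum_{|k|>K}|k|^{-4}h_\ka^2\lesssim K^{-2/3}.
\end{equation}
Collinear indices have $h_\ka=|k|$, so $\Phi_{\rm co}=\cO(K^{-1/3})$. In the rest of this section sums run over regular indices, for which $h_\ka=1/\vartheta_\ka$.

\subsection{The phases}

Let
\[
 m(t)=\frac{\nu t}{2\tau}\sum c_\ka^2=O(K).
\]
By \eqref{alg1}, $\Pi_\om(V[a]+\Phi_{\rm lo})\Pi_\om=v\Pi_\om$ for a real field $v$. Define $S$ by
\[
 (\partial_t+\om\cdot\nabla)S=-v-m,\qquad S(t_0)=0,
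\]
and put
\[
 V_1=M\beta+V[a]+\Phi_{\rm lo}+\partial_tS+\alpha\cdot\nabla S .
\]
The fields $\nabla S$ and $V_1$ are affine in the low modes, so they are amplitudes of size $K^C$. By construction,
\begin{equation}\label{V1}
 \Pi_\om V_1\Pi_\om=-m\Pi_\om .
\end{equation}

For the regular modes set
\[
 b_\ka=\frac{e_\ka\cdot\om}{1-\om\cdot\om_\ka},\qquad
 S'=\sum c_\ka\frac{ib_\ka}{\tau_\ka}z_\ka e^{i\phi_\ka},\qquad
 \widetilde\Gamma_\ka=\Gamma_\ka+2b_\ka\Pi_{-\om_\ka}.
\]
We have $1-\om\cdot\om_\ka=\vartheta_\ka^2/2$ and $|e_\ka\cdot\om|\le\vartheta_\ka$, hence $|b_\ka|\le2h_\ka$. The field $S'$ is real, and $S'=\cO(K^{-1/3})$ by \eqref{tail}. The choice of $b_\ka$ gives
\begin{equation}\label{gauge}
 \Pi_\om\widetilde\Gamma_\ka\Pi_\om=0 .
\end{equation}

Until Section \ref{Ito}, the derivative $\partial_t$ is not applied to the factors $z_\ka(t)$ in $S'$, or to those in the field $u_1$ below. With this convention,
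\[
 \widetilde\Phi:=\Phi_{\rm re}+(\partial_t+\alpha\cdot\nabla)S'
 =\sum c_\ka z_\ka e^{i\phi_\ka}\widetilde\Gamma_\ka=\cO(KN^{1/2}),
\]
where the bound comes from \eqref{sum1}. For any spinor $X$,
\begin{equation}\label{conj}
 (i\partial_t-H)(e^{iS+iS'}X)=e^{iS+iS'}(L-V_1-\widetilde\Phi-\Phi_{\rm co})X .
\end{equation}

\subsection{The first corrector}

Define
\[
 G_\ka=\frac{\Pi_{\om_\ka}\Gamma_\ka\Pi_\om}{\tau(1-\om\cdot\om_\ka)},\qquad
 u_1=\sum c_\ka z_\ka e^{i\phi_\ka}G_\ka u .
\]
By \eqref{alg2}, $\norm{G_\ka}=h_\ka/|\tau|$. By \eqref{gauge},
\[
 \Pi_{\om_\ka}\Gamma_\ka\Pi_\om=\Pi_{\om_\ka}\widetilde\Gamma_\ka\Pi_\om
 =\Pi_{\om_\ka}\Pi_{-\om}\widetilde\Gamma_\ka\Pi_\om .
\]
So \eqref{alg2} gives $2\tau\Pi_{-\om}G_\ka=\widetilde\Gamma_\ka\Pi_\om$, while $\Pi_{-\om_\ka}G_\ka=0$. Using \eqref{alg3} twice, we get
\begin{equation}\label{first}
 L(e^{i\phi}u_1)=e^{i\phi}(\widetilde\Phi u+u_1'),\qquad
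 u_1'=\sum c_\ka z_\ka e^{i\phi_\ka}L(G_\ka u).
\end{equation}
Both $u_1$ and $u_1'$ are $\cO(K^2N^{-1/2})$, by \eqref{sum1}.

\subsection{The second corrector}

The product $\widetilde\Phi u_1$ is not small, and we examine it more closely. Since $G_\ka=\Pi_{\om_\ka}G_\ka$ and $|\om_\ka-\om_{\ka'}|\le\vartheta_\ka+\vartheta_{\ka'}$, it follows from \eqref{alg2} that
\begin{equation}\label{null}
 \norm{\widetilde\Gamma_{\ka'}G_\ka}
 \le\bigl(1+2h_{\ka'}(\vartheta_\ka+\vartheta_{\ka'})\bigr)\frac{h_\ka}{|\tau|}
 \le\frac{3(h_\ka+h_{\ka'})}{|\tau|}.
\end{equation}
Let $Q_2$ be the off-diagonal part of $\widetilde\Phi u_1$. As $\sigma/|\tau|\lesssim K$, the field $e^{i\phi}Q_2$ is covered by Proposition \ref{NR}(iii) with $B=K$.

In the diagonal part, the pairs $\ka'=\bar\ka$ have expectation
\[
 Q_0=\nu t\sum c_\ka^2\widetilde\Gamma_\ka G_\ka u
 =\nu t\sum c_\ka^2\frac{\Pi_{-\om_\ka}u}{\tau(1-\om\cdot\om_\ka)}.
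\]
This is an amplitude of size $K^2$, and \eqref{alg2} gives
\begin{equation}\label{Q0}
 \Pi_\om Q_0=mu .
\end{equation}
By \eqref{cov}, \eqref{null}, Cauchy-Schwarz and \eqref{tail}, the expectations of the other diagonal pairs add up to at most
\[
 C|\tau|^{-1}\sum|k|^{-3}h_\ka\lesssim|\tau|^{-1}N^{1/2}.
\]
The centred diagonal part is $\cO(|\tau|^{-1})$, by \eqref{orth} and \eqref{tail}. Thus
\[
 \widetilde\Phi u_1=Q_0+Q_2+\cO(KN^{-1/2}).
\]

Now put
\[
 Y=e^{i\phi}(V_1u-Lu+Q_0)+e^{i\phi}Q_2 .
\]
The projection $\Pi_\om$ annihilates the bracket, by \eqref{V1}, \eqref{Q0} and $(\partial_t+\om\cdot\nabla)u=0$. Cases (i) and (iii) of Proposition \ref{NR} on $[t_0,T]$ therefore give $\Lambda\cR Y=\cO(K^CN^{-1/20})$. We define
\[
 X=e^{i\phi}(u+u_1)+\cR Y,\qquad \Psi=e^{iS+iS'}X .
\]
Then $X=\cO(1)$ and $\Psi=e^{i\phi+iS}u+\cO(K^{-1/3})$. By \eqref{LR} and \eqref{first},
\begin{multline*}
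 (L-V_1-\widetilde\Phi-\Phi_{\rm co})X\\
 =e^{i\phi}(u_1'-V_1u_1)-(i\Lambda+V_1+\widetilde\Phi)\cR Y-\Phi_{\rm co}X+\cO(KN^{-1/2}).
\end{multline*}
The term $\Phi_{\rm co}X$ is $\cO(K^{-1/3})$, and all the others are $\cO(K^CN^{-1/20})$. Hence \eqref{conj} is $\cO(K^{-1/3})$.

\subsection{The It\^o terms}\label{Ito}

It remains to differentiate the factors $z_\ka(t)$ in $S'$ and $u_1$. Every other ingredient of $\Psi$ is continuously differentiable in $t$. Put
\[
 d_\ka=c_\ka\bigl(|b_\ka|/|k|+\norm{G_\ka}\bigr),\qquad\text{so that}\qquad \sum d_\ka^2\lesssim K^{-2/3}.
\]
Both $S'$ and $u_1$ are linear in the variables $z_\ka$. Therefore
\[
 \partial_{z_\ka}\Psi=\cO(d_\ka),\qquad \partial_{z_\ka}\partial_{z_{\ka'}}\Psi=\cO(d_\ka d_{\ka'}).
\]
The covariation $d[z_\ka,z_{\ka'}]$ has modulus at most $\nu\,dt$, and vanishes unless $\ka\sim\ka'$. It\^o's formula now gives \eqref{appeq} with $d\cM=i\sum\partial_{z_\ka}\Psi\,dz_\ka$. The drift error $F$ is \eqref{conj} plus a term $\cO(\sum d_\ka^2)$, and $\E\norm{\cM(T)}_{L^2}^2\lesssim\sum d_\ka^2$. Proposition \ref{Wave} is proved.

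\section{The white noise limit}\label{White}

We prove Theorem \ref{T1} by constructing an approximate solution with current \eqref{dust}.

\subsection{The initial layer}

Let $\mathsf y''+s\mathsf y=0$, $\mathsf y(0)=1$ and $\mathsf y'(0)=0$. The asymptotics of the Airy functions \cite[Chapter 11]{Olver} give
\begin{equation}\label{Airy}
 |\mathsf y(s)|+s^{-1/2}|\mathsf y'(s)|\lesssim s^{-1/4}\qquad(s\ge1).
\end{equation}
Put
\[
 \lambda=(\sigma\nu/2)^{1/3}\sim N^{1/3},\qquad t_0=K/\lambda,\qquad y(t)=\mathsf y(\lambda t),
\]
so that $y''=-\frac12\sigma\nu ty$. Define
\[
 g_\ka(t)=-i\sqrt\sigma\int_0^tz_\ka(s)y(s)\,ds .
\]
By \eqref{cov} and the equation for $y$,
\begin{equation}\label{zg}
 \sqrt\sigma\,\E z_{\bar\ka}(t)g_\ka(t)=2iy'(t).
\end{equation}
It follows that $\frac d{dt}\E|g_\ka|^2=-4yy'$, and hence
\begin{equation}\label{gg}
 \E|g_\ka|^2=2(1-y^2).
\end{equation}
In particular $|y|\le1$. For $t\le t_0$ and $\ka'\ne\ka$, the second part of \eqref{cov} gives
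\begin{equation}\label{small}
 |\E\overline{z_{\ka'}}g_\ka|\lesssim N^{1/2}t_0/|k|,\qquad
 |\E\overline{g_{\ka'}}g_\ka|\lesssim Nt_0^2/|k| .
\end{equation}

Set
\[
 v_\ka=\Gamma_\ka\Pi_{-\om_\ka}\psi_0=\Pi_{\om_\ka}\Gamma_\ka\psi_0,\qquad
 w=\sum\gamma_\ka g_\ka e^{i\phi_\ka}v_\ka=\cO(1).
\]
By \eqref{alg3},
\[
 Lw=y\Phi\psi_0-Y_1+\cO(1),\qquad
 Y_1=\sqrt\sigma\,y\sum\gamma_\ka z_\ka e^{i\phi_\ka}\Pi_{-\om_\ka}\Gamma_\ka\psi_0 .
\]
Let $Y_2$ be the off-diagonal part of $\Phi w$. By \eqref{zg} and \eqref{sum0}, the pairs $\ka'=\bar\ka$ have expectation
\[
 2iy'\sum\gamma_\ka^2\Pi_{-\om_\ka}\psi_0=iy'\psi_0 .
\]
The other diagonal expectations add up to $O(t_0\log N)$, by \eqref{small} and \eqref{sum2}. The centred diagonal part is $\cO(N^{-1/2})$, by \eqref{orth} and \eqref{sum0}. So on $[0,t_0]$,
\[
 \Phi w=iy'\psi_0+Y_2+\cO(1)=L(y\psi_0)+Y_2+\cO(1).
\]

On this interval $\sqrt\sigma z_\ka$, $g_\ka'$ and, by \eqref{zg}, $y'$ are $\cO(K^{1/2}N^{1/3})$. The increments of $\sqrt\sigma z_\ka$ have size $N^{1/2}|t-s|^{1/2}$. Since $g_\ka$ and $y$ are $\cO(1)$, their increments have size at most $K^{1/4}N^{1/6}|t-s|^{1/2}$. The amplitudes in $Y_1$ and $Y_2$ therefore have size $KN^{1/3}$. With $Y=Y_1+Y_2$, Proposition \ref{NR} yields
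\[
 \Lambda\cR Y=\cO(KN^{1/3-1/20}),\qquad\text{and so}\qquad \cR Y=\cO(KN^{-1/6}).
\]
For $0\le t<t_0$ we define
\[
 \Psi=y\psi_0+w+\cR Y .
\]
Then $\Psi(0)=\psi_0$ and $\Psi=\cO(1)$. Equation \eqref{appeq} holds with $\cM=0$ and
\[
 F=-(i\Lambda+\Phi)\cR Y+\cO(1)=\cO(KN^{1/3-1/20}),
\]
because $\Phi=\cO(\Lambda)$. As $t_0\sim KN^{-1/3}$, this interval contributes $O(K^2N^{-1/20})$ to \eqref{apperr}.

\subsection{Decorrelation}

From now on we keep only the indices with $|k|\ge N/K$. By \eqref{sum1}, the others have total weight $\sum\gamma_\ka^2\lesssim K^{-1}$. Let $\widehat g_\ka$ be the conditional expectation of $g_\ka(t_0)$ given all the $z_{\ka'}(t_0)$, and put
\[
 \zeta_\ka=g_\ka(t_0)-\widehat g_\ka .
\]
The variable $\widehat g_\ka$ is the orthogonal projection of $g_\ka(t_0)$ onto the span of the eight variables $z_{\ka'}(t_0)/\sqrt{\nu t_0}$ with $\ka'\sim\ka$. By \eqref{cov}, their Gram matrix is $I+O(N^{-2/3})$. For $\ka'=\ka$, the inner product with $g_\ka(t_0)$ has modulus
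\[
 \frac{2|y'(t_0)|}{\sqrt{\sigma\nu t_0}}=\sqrt{2/K}\,|\mathsf y'(K)|\lesssim K^{-1/4},
\]
by \eqref{zg} and \eqref{Airy}. For $\ka'\ne\ka$ it is $O(KN^{-1/2})$, by \eqref{small}. Hence $\E|\widehat g_\ka|^2\lesssim K^{-1/2}$. Together with \eqref{Airy}, \eqref{gg} and \eqref{small}, this gives
\begin{gather}
 \E\overline{\zeta_{\ka'}}\zeta_\ka=2\delta_{\ka\ka'}+O(K^{-1/2}),\label{zeta}\\
 \Psi(t_0-)=\sum\gamma_\ka\zeta_\ka e^{i\phi_\ka(t_0)}v_\ka+\cO(K^{-1/4}).\label{left}
\end{gather}

The $\zeta_\ka$ are centred, jointly Gaussian and $\mathcal F_{t_0}$-measurable, and different blocks are independent. They are independent of the values $z_{\ka'}(t_0)$ by construction, and later increments are independent of $\mathcal F_{t_0}$. The family $(\zeta_\ka)$ is therefore independent of the $\sigma$-algebra $\cG$ generated by all $z_{\ka'}(t)$ with $t\ge t_0$.

\subsection{Free streaming}

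Apply Proposition \ref{Wave} with the phase $\phi_\ka$ and the amplitude $u_\ka=v_\ka(x-t\om_\ka)$. This gives $\cG$-measurable fields $\Psi_\ka,S_\ka,F_\ka,\cM_\ka$. For $t_0\le t\le T$ define
\[
 \Psi=\sum\gamma_\ka\zeta_\ka\Psi_\ka .
\]
This process is adapted, and it satisfies \eqref{appeq} with the corresponding sums of the $F_\ka$ and $\cM_\ka$.

If the $X_\ka$ are $\cG$-measurable, then $\sum\gamma_\ka\zeta_\ka X_\ka$ is conditionally Gaussian. So for $q\ge2$,
\[
 \Bigl\Vert\sum\gamma_\ka\zeta_\ka X_\ka\Bigr\Vert_{L^q(\Omega)}
 \le C_q\Bigl\Vert\Bigl(\sum\gamma_\ka^2|X_\ka|^2\Bigr)^{1/2}\Bigr\Vert_{L^q(\Omega)}
 \le C_q\sup_\ka\norm{X_\ka}_{L^q(\Omega)}.
\]
The bounds of Proposition \ref{Wave} thus pass to the sum. We get $\Psi=\cO(1)$, $F=\cO(K^{-1/3})$, $\E\norm{\cM(T)}_{L^2}^2\lesssim K^{-2/3}$, and
\[
 \Psi=w_0+\cO(K^{-1/3}),\qquad w_0=\sum\gamma_\ka\zeta_\ka e^{i\phi_\ka+iS_\ka}u_\ka .
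\]
Since $S_\ka(t_0)=0$ and $u_\ka(t_0)=v_\ka+O(t_0)$, comparison with \eqref{left} shows that the jump of $\Psi$ is $\cO(K^{-1/4})$.

It remains to compute the current. By \eqref{alg4},
\[
 2J[u_\ka]=2(1,\om_\ka)|\Pi_{-\om_\ka}\psi_0(x-t\om_\ka)|^2
 =(1,\om_\ka)(\rho_0-\om_\ka\cdot\mathbf j_0)(x-t\om_\ka).
\]
Hence \eqref{zeta} and \eqref{sum3} give $\E(J[w_0]\mid\cG)=j+O(K^{-1/2})$. Lemma \ref{Current} applies to $w_0$ with $B=K^C$. We conclude that
\begin{equation}\label{end}
 \E\norm{\Psi(t)}_{H^{-1/2}}+\E\norm{J[\Psi(t)]-j(t)}_{H^{-1/2}}\lesssim K^{-1/3}
 \qquad(t_0\le t\le T).
\end{equation}
So $\Psi$ satisfies Definition \ref{Approx} with $c=\delta/4$. As $t_0\to0$, Theorem \ref{T1} follows from \eqref{end} and Proposition \ref{Stab}.

\section{Mass counterterms}\label{Mass}

Here we prove Theorem \ref{T2}. Let $H_N=D+M_N\beta+V[P_Na_N]+\Phi$. We shall find an adapted process $\eta=\cO(N^{-1/2})$ with $\eta(0)=0$ such that
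\begin{equation}\label{test}
 i\,d\eta=(D+M_N\beta+\Phi)\eta\,dt+(\chi+F)\,dt+d\cM,
\end{equation}
where $F=\cO(N^{-1/100})$ and $\E\norm{\cM(T)}_{L^2}^2\lesssim N^{-1}$.

This is enough. Since $H_N$ is symmetric, \eqref{test} gives
\[
 i\langle\psi_N(T),\eta(T)\rangle
 =\int_0^T\langle\psi_N,\chi+F-V[P_Na_N]\eta\rangle\,dt+\int_0^T\langle\psi_N,d\cM\rangle,
\]
where $\langle u,v\rangle=\int u^*v\,dx$. Conservation of charge and Lemma \ref{L1} give $\norm{P_Na_N}_{L^\infty L^p}\lesssim N^{1/10}$ for some $p>2$. So every term except the one containing $\chi$ tends to zero in $L^1(\Omega)$.

If $|M_N|\ge N^{1/2+1/50}$, take $\eta=-\beta\chi/M_N$. Then $\cM=0$ and $F=(L-\Phi)\eta=\cO(N^{-1/50})$.

Otherwise, note that $\Theta$ is bounded below on the support of $\chi$, and put
\[
 \eta_1=-\frac2{\sqrt\sigma\,\Theta(t)}\sum\gamma_\ka z_\ka e^{i\phi_\ka}\Gamma_\ka\Pi_{-\om_\ka}\chi .
\]
By \eqref{alg3}, $i\,d\eta_1=D\eta_1\,dt+\cO(N^{-1/2})\,dt+d\cM$, with $\cM$ as required. By \eqref{cov}, \eqref{orth} and Lemma \ref{Sums},
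\[
 \Phi\eta_1=-\chi+Y_2+\cO(N^{-1}\log N),
\]
where the off-diagonal part $Y_2$ has amplitudes of size one. By \eqref{alg1}, the field $Y_1=M_N\beta\eta_1$ is covered by Proposition \ref{NR}(ii) with $B=N^{1/50}$.

Set $Y=Y_1+Y_2$ and $\eta=\eta_1+\cR Y$. Then $\cR Y=\cO(N^{-1/2+1/50-1/20})$, and \eqref{test} holds with
\[
 F=-(i\Lambda+M_N\beta+\Phi)\cR Y+\cO(N^{-1/2})=\cO(N^{2/50-1/20})=\cO(N^{-1/100}).
\]
This proves Theorem \ref{T2}.

\section{The weak noise limit}\label{Weak}

We prove Theorem \ref{T3}. Now $\Phi=\sum\gamma_\ka z_\ka e^{i\phi_\ka}\Gamma_\ka=\cO(1)$. Let $(\chi,W,f,a)$ be the smooth solution of \eqref{aeq}, \eqref{HTL} on $[0,T]$, and define $u_\ka$ by
\[
 i\nabla_{\om_\ka}u_\ka=z_\ka\Pi_{-\om_\ka}\chi,\qquad u_\ka(0)=0 .
\]
Integration along rays gives
\[
 u_\ka(t,x)=\int_0^tz_\ka(s)\mathcal K(t,s,x,\om_\ka)\,ds,\qquad
 W(t,x,\om)=\int_0^t\Theta(s)\mathcal K(t,s,x,\om)\,ds,
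\]
with the same smooth deterministic kernel $\mathcal K=\Pi_{-\om}\mathcal K$. Therefore
\begin{equation}\label{Wf}
 \E z_{\bar\ka}u_\ka=W(\cdot,\om_\ka),\qquad \E|u_\ka|^2=f(\cdot,\om_\ka).
\end{equation}
The first identity follows from \eqref{cov}. It shows that $\E|u_\ka|^2$ solves the transport equation for $f$, which gives the second.

Put $w=\sum\gamma_\ka e^{i\phi_\ka}\Gamma_\ka u_\ka$. By \eqref{alg3},
\[
 (L-M\beta-V[a])w=\Phi\chi-Y_1,\qquad Y_1=\sum\gamma_\ka e^{i\phi_\ka}y_\ka,
\]
where
\[
 y_\ka=z_\ka\Gamma_\ka\chi-(L-M\beta-V[a])\Gamma_\ka u_\ka .
\]
This amplitude has type $\ka$ and size one, and $\Pi_{\om_\ka}y_\ka=0$ by \eqref{alg4}. Next, \eqref{cov}, \eqref{orth}, \eqref{Wf} and Lemma \ref{Sums} give
\[
 \Phi w=\int_{S^2}W\,d\om+Y_2+\cO(N^{-1}\log N),
\]
where the off-diagonal part $Y_2$ has amplitudes of size one.

Let $Y=Y_1+Y_2$ and $\Psi=\chi+w+\cR Y$. Then $\Psi(0)=\psi_0$ and $\Psi=\cO(1)$. By the equation for $\chi$ and Proposition \ref{NR},
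\[
 (i\partial_t-H)\Psi=-(i\Lambda+M\beta+V[a]+\Phi)\cR Y+\cO(N^{-1}\log N)=\cO(N^{-1/20}).
\]
For the current, \eqref{alg4}, \eqref{cov}, \eqref{Wf} and Lemma \ref{Sums} yield
\[
 \E J[w]=\int_{S^2}(1,\om)f\,d\om+O(N^{-1}\log N).
\]
Apply Lemma \ref{Current} with trivial $\cG$ and $B\lesssim1$. Its first bound also controls the cross terms between $\chi$ and $w$, since $\chi$ is smooth. As $\cR Y=\cO(N^{-1/2})$, we obtain
\[
 \E\norm{\Psi(t)-\chi(t)}_{H^{-1/2}}+\E\norm{J[\Psi(t)]-j(t)}_{H^{-1/2}}\lesssim N^{-1/3}
 \qquad(0\le t\le T).
\]
Thus $\Psi$ is an approximate solution with current $j$, and Proposition \ref{Stab} completes the proof.

\section{Non-resonance estimates}\label{Nonres}

It remains to prove Proposition \ref{NR}. Since $\cR Y$ has degree at most two, we need only estimate its second moment.

\subsection{A single oscillation}

\begin{lemma}\label{Single}
Let $n\in\Z^3$ and $E\in\R$, and let $y$ be an amplitude of size $B$. Then, for all $t$ and $x$,
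\[
 \norm{\Lambda\cR(e^{i(n\cdot x-Et)}y)(t,x)}_{L^2(\Omega)}\lesssim B .
\]
The bound improves to $BN^{-1/12}$ if $y$ takes values in the span of those eigenvectors of $E-\alpha\cdot n$ whose eigenvalues have modulus at least $N^{7/12}$.
\end{lemma}

\begin{proof}
Put $\mathsf S=E-\alpha\cdot n$. Up to a factor of modulus one, the quantity to be estimated is
\[
 \Lambda\sum_{l\in\Z^3}e^{il\cdot x}\int_0^{t-t_1}e^{-\Lambda r}e^{ir(\mathsf S-\alpha\cdot l)}\,\widehat y(t-r,l)\,dr .
\]
The Fourier coefficients obey the amplitude bounds with an extra factor $\langle l\rangle^{-4}$. Since the matrices are Hermitian,
\[
 \norm{e^{ir(\mathsf S-\alpha\cdot l)}-e^{ir\mathsf S}}\le\min(2,r|l|)\le(2r|l|)^{1/2}.
\]
We may therefore replace $e^{ir(\mathsf S-\alpha\cdot l)}\widehat y(t-r,l)$ by $e^{ir\mathsf S}\widehat y(t,l)$. The error in $L^2(\Omega)$ is at most
\[
 CBN^{1/6}\sum_l\langle l\rangle^{-7/2}\int_0^\infty\Lambda e^{-\Lambda r}r^{1/2}\,dr
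 \lesssim BN^{1/6}\Lambda^{-1/2}=BN^{-1/12}.
\]
What is left is $\Lambda\int_0^{t-t_1}e^{-r(\Lambda-i\mathsf S)}dr$ applied to $y(t,x)$. On an eigenspace with eigenvalue $s$, this operator has norm at most $2\min(1,\Lambda/|s|)$. Both claims follow.
\end{proof}

In case (i) of Proposition \ref{NR} we have $\mathsf S=2\tau\Pi_{-\om}$, so the improved bound applies. In case (ii) it applies whenever $|k|\ge N^{7/12}$. The remaining indices have weight $O(N^{-5/12})$ by \eqref{sum1}. As $\cR$ preserves types, \eqref{orth} proves case (ii).

\subsection{Counting resonant pairs}

In case (iii), call the pair $(\ka,\ka')$ \emph{resonant} if
\[
 \bigl|\,|\tau+\tau_\ka+\tau_{\ka'}|-|\tau\om+n_\ka+n_{\ka'}|\,\bigr|<N^{7/12}.
\]
The eigenvalues of $E-\alpha\cdot n$ are $E\pm|n|$, so the improved bound of Lemma \ref{Single} holds for every other pair. By \eqref{orth}, \eqref{sum1} and the symmetry between $\ka$ and $\ka'$,
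\begin{equation}\label{count}
 \E|\Lambda\cR Y|^2\lesssim B^2N^{-1/6}\log N+B^2\sum_{\text{resonant}}\gamma_\ka^2\gamma_{\ka'}^2h_\ka^2 .
\end{equation}
Put $E=\tau+\tau_\ka$ and $P=\tau\om+n_\ka$. By \eqref{sum1}, the pairs with $|P|\le N^{7/8}$ or $|k'|\le N^{7/8}$ contribute $O(N^{-1/8}\log N)$ to the last sum.

Now fix $\ka$ with $|P|>N^{7/8}$, and fix the sign and polarisation of $\ka'$. Resonance implies $|q(k')|\le6N^{19/12}$, where
\[
 q(k')=(E\pm|k'|)^2-|P\pm k'|^2=E^2-|P|^2\pm2(E|k'|-P\cdot k').
\]
The function $q$ has Lipschitz constant $O(N)$, so $|q|\lesssim N^{19/12}$ on the whole unit cube centred at $k'$. On a sphere of radius $r\ge N^{7/8}/2$, this condition confines the cosine of the angle with $P$ to an interval of length
\[
 O\Bigl(\frac{N^{19/12}}{r|P|}\Bigr)=O(N^{-1/6}).
\]
The corresponding set of directions has measure $O(N^{-1/6})$. We use $\gamma_{\ka'}^2\lesssim N^{-1}|k'|^{-2}$ and compare the sum with an integral in polar coordinates. The total weight of the resonant $\ka'$ with $|k'|>N^{7/8}$ is then at most
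\[
 \frac CN\int_0^{2N}N^{-1/6}\,dr\lesssim N^{-1/6}.
\]
Summing against $\gamma_\ka^2h_\ka^2$ gives $O(N^{-1/6}\log N)$. Hence \eqref{count} is bounded by a multiple of $B^2N^{-1/8}\log N\lesssim B^2N^{-1/10}$. This proves Proposition \ref{NR}.

\end{document}
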